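# Holomorphic curves in the complement of a ball and the positive cones of a compact Kähler manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let $X$ be a compact Kähler manifold of dimension $n\ge 2$ and let $B\subset X$ be an arbitrarily small ball. We show that $X\smallsetminus\overline B$ is covered by closed complex curves. These curves have integral classes in the cohomology of $X$, and for every Kähler form $\omega$ the class of $\omega^{n-1}$ is a finite positive combination of them. Thus the Hodge conjecture for curve classes, which fails on Kähler manifolds, holds once a ball is removed. We deduce that the interior of the movable cone is generated by such curves, and that big classes and Kähler classes are detected by them, as on a projective manifold.*

## §0 Introduction

On a projective manifold, positivity can be read off from curves. Kleiman's criterion does this for ampleness. The theorem of Boucksom, Demailly, Păun and Peternell [BDPP] does it for pseudo-effectivity, using curves that cover the manifold. Both rest on the fact that a power $H^{n-1}$ of a very ample class is the class of a curve through any given point.

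**0.1 Problem.** *Is there a substitute for these complete intersection curves on an arbitrary compact Kähler manifold?*

A general complex torus contains no compact curve. For this reason the known Kähler statements use currents in place of curves. This applies to the description of the Kähler cone by Demailly and Păun [DP04]. It applies also to the duality between the pseudo-effective and movable cones, conjectured in [BDPP] and proved by Witt Nyström [WN19] for projective manifolds and by Tosatti [To26] in general.

We show that the obstruction to the existence of curves can be confined to one ball, of any size and at any place. Let $B\subset X$ be a ball. A *$B$-curve* is a closed analytic subset $C\subset X\smallsetminus\overline B$ of pure dimension one. Since $\overline B$ is contractible, $C$ has an integral class $\{C\}\in H^{2n-2}(X,\mathbb R)$.

**0.2 Theorem.** *Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$. Let $B\subset X$ be a ball, let $x_0\in X\smallsetminus\overline B$, and let $A\subsetneq X$ be a closed analytic subset. There are smooth $B$-curves $C_1,\dots,C_N$ and real numbers $c_j>0$ such that*
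$$\{\omega\}^{n-1}=\sum_{j=1}^N c_j\{C_j\}\qquad\text{in }H^{2n-2}(X,\mathbb R).$$
*Each $C_j$ passes through $x_0$, has no component contained in $A$, and moves in a holomorphic family of $B$-curves which covers a neighbourhood of $x_0$.*

The $C_j$ need not be connected, and their individual classes are in general not of type $(n-1,n-1)$. By examples of Zucker [Zu77], rational classes of that type need not be combinations of compact curves; see also Voisin [Vo02]. In contrast, we obtain:

**0.3 Corollary.** *For every ball $B$, every rational class of type $(n-1,n-1)$ on $X$ is a rational linear combination of classes of smooth $B$-curves.*

Together with [DP04] and [To26], Theorem 0.2 gives the two projective criteria on every compact Kähler manifold.

**0.4 Theorem.** *Let $\alpha\in H^{1,1}_{\mathbb R}(X)$.*

*(i) $\alpha$ is big if and only if there are $\varepsilon>0$, a ball $B$ and a closed analytic set $A\subsetneq X$ such that $\alpha\cdot C\ge\varepsilon\,\omega\cdot C$ for all irreducible $B$-curves $C\not\subset A$.*

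*(ii) $\alpha$ is Kähler if and only if there is $\varepsilon>0$ such that $\alpha\cdot C\ge\varepsilon\,\omega\cdot C$ for all balls $B$ of diameter less than $\varepsilon$ and all $B$-curves $C$.*

Two earlier existence theorems are close to 0.2. Donaldson [Do96] constructs compact curves which are only approximately holomorphic. Drinovec Drnovšek and Forstnerič [DF07] construct properly immersed holomorphic curves when there is an exhaustion whose Levi form has two positive eigenvalues at infinity. The manifold $X\smallsetminus\overline B$ is strongly pseudoconcave, so their theorem does not apply.

The proof has two parts.

A. *We construct $n-1$ closed positive currents in $\{\omega\}$ whose supports meet along a set $Z$, and a function which is strictly plurisubharmonic near $Z$ except inside $B$* (§3).

B. *We modify the currents near their supports until their potentials are extremely negative on the new supports* (§4).

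After these two steps the part of the common support outside $B$ has a Stein neighbourhood. There the currents can be replaced by divisors, and the divisors cut out the curves (§5).

Several ingredients come from elsewhere. The currents in A are a generic version of those of [To26, Prop. 2.1]. The duality argument in A follows Sullivan [Su76] and Harvey–Lawson [HL83], and its link with local maximum sets goes back to Słodkowski [Sl86] and Sibony [Si17]. The approximation of currents by divisors with control of the support is in the spirit of Duval–Sibony [DS95]. The iteration in B resembles Wermer's construction [We82], and is related to Witt Nyström's suggestion of using currents with pluripolar support, discussed in [To26]. Removing the $(0,2)$-part of a rational class on an open subset is also the starting point of [LMMQ26].

The Kähler hypothesis is used throughout. In particular, we do not settle the transcendental Morse conjecture [BDPP, 10.1] on non-Kähler manifolds.

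## §1 Curves and cones in the complement of a ball

Throughout, $(X,\omega)$ is a compact connected Kähler manifold of dimension $n\ge2$. We put $d^c=\frac1{2\pi i}(\partial-\overline\partial)$. If $f$ is a holomorphic section of a Hermitian line bundle with Chern form $\Theta$, then $dd^c\log|f|=[f=0]-\Theta$. If $F$ is a holomorphic function, then $d^c\operatorname{Re}F=\frac1{2\pi}d\operatorname{Im}F$. We write psh for plurisubharmonic. A function $u$ is called *flat* on an open set if $\omega+dd^cu=0$ there.

**1.1 Definition.** *A ball $B\subset X$ is the image of the unit ball of $\mathbb C^n$ under a biholomorphism defined near the closed unit ball. If $C$ is a $B$-curve and $\alpha\in H^2(X,\mathbb R)$, we set*
$$\alpha\cdot C=\int_C\theta,$$
*where $\theta$ is a smooth representative of $\alpha$ with compact support in $X\smallsetminus\overline B$.*

This is well defined, because $H^2_c(X\smallsetminus\overline B)\to H^2(X)$ is an isomorphism for real and for integer coefficients. By Poincaré duality, $\alpha\mapsto\alpha\cdot C$ defines an integral class $\{C\}$. By the maximum principle, every component of $C$ meets the complement of a slightly larger ball. Hence $C$ has finitely many irreducible components.

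**1.2 Direct images.** Let $\pi:Y\to X$ be a holomorphic map from a compact manifold, and let $\widetilde B\Subset\pi^{-1}(B)$ be a ball. If $\widetilde C$ is a $\widetilde B$-curve, the proper direct image of $\widetilde C\smallsetminus\pi^{-1}(\overline B)$ is a sum of irreducible $B$-curves with positive integer multiplicities. Its class is $\pi_*\{\widetilde C\}$.

Let $\mathcal E\subset H^{1,1}_{\mathbb R}(X)$ be the pseudo-effective cone, whose interior consists of the big classes. Let $\mathcal M\subset H^{n-1,n-1}_{\mathbb R}(X)$ be the movable cone of [BDPP]. The next two results are needed only for the applications, and not for Theorem 0.2.

**1.3 Theorem** (Demailly–Păun [DP04]). *A class $\alpha$ is nef if and only if $\int_Y\alpha\wedge\gamma^{d-1}\ge0$ for all irreducible analytic sets $Y\subset X$ of dimension $d\ge1$ and all Kähler forms $\gamma$.*

**1.4 Theorem** (Tosatti [To26]). *The cones $\mathcal E$ and $\mathcal M$ are dual. Moreover $\mathcal M$ is the closed convex cone generated by the classes $\mu_*\{\widetilde\omega\}^{n-1}$, where $\mu:\widetilde X\to X$ is a modification and $\widetilde\omega$ is a Kähler form on $\widetilde X$.*

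## §2 Consequences of the existence theorem

In this section we assume Theorem 0.2.

*Proof of Corollary 0.3.* By the hard Lefschetz theorem, the classes $\{\omega\}^{n-1}$ with $\omega$ Kähler fill an open subset of $H^{n-1,n-1}_{\mathbb R}(X)$. So this space lies in the real span of the classes of smooth $B$-curves. A rational vector in the real span of integral vectors lies in their rational span. ∎

**2.1 Theorem.** *Fix a ball $B$ and a closed analytic set $A\subsetneq X$.*

*(i) Every class in the interior of $\mathcal M$ is a finite positive combination of classes of irreducible $B$-curves not contained in $A$. If the class is rational, the coefficients can be taken rational.*

*(ii) If $\alpha\notin\mathcal E$, then $\alpha\cdot C<0$ for some irreducible $B$-curve $C\not\subset A$.*

*Proof.* Let $\Gamma$ be the convex cone generated by these curves. Let $(\widetilde X,\widetilde\omega)$ be as in 1.4. Apply Theorem 0.2 on $\widetilde X$, with a ball $\widetilde B\Subset\mu^{-1}(B)$ and the analytic set $\mu^{-1}(A)$. By 1.2 we get $\mu_*\{\widetilde\omega\}^{n-1}\in\Gamma$.

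The convex cone generated by these classes is dense in $\mathcal M$, so it contains the interior of $\mathcal M$. This gives the first assertion of (i). The second holds because a nonempty rational polyhedron contains a rational point. Finally, if $\alpha\notin\mathcal E$, then by 1.4 it is negative on some interior point of $\mathcal M$, and (ii) follows. ∎

The converse implications need the following observation.

**2.2 Lemma.** *Let $T\in\alpha$ be a closed positive current which is smooth outside an analytic set $A$ and positive definite at a point $p\notin A$. Then $p$ has a neighbourhood $U$ such that $\alpha\cdot C\ge0$ for all balls $B\Subset U$ and all irreducible $B$-curves $C\not\subset A$.*

*Proof.* Near $p$, write $T=dd^c\varphi$, where $\varphi$ has a strict minimum $0$ at $p$. Replace $\varphi$ by a regularized maximum of $\varphi$ and a small positive constant. This gives a closed positive current $T'\in\alpha$, smooth outside $A$ and zero on a neighbourhood $U$ of $p$.

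Let $B\Subset U$ and write $T'=\theta+dd^c\psi$, with $\theta$ smooth and zero near $\overline B$. Then $\psi$ is pluriharmonic near $\overline B$. Using a cutoff and changing $\theta$, we may assume that $\psi$ also vanishes near $\overline B$. The restriction of $\psi$ to $C$ is not identically $-\infty$ and has compact support. Hence $\int_C\theta=\int_CT'\ge0$. ∎

*Proof of Theorem 0.4.* (i) If $\alpha$ is big, then for small $\varepsilon$ the class $\alpha-\varepsilon\{\omega\}$ contains a Kähler current which is smooth outside a proper analytic set [De92]. Lemma 2.2 applies to this current. Conversely, the stated inequality gives $\alpha-\varepsilon\{\omega\}\in\mathcal E$ by 2.1(ii).

(ii) Suppose that $\alpha-\varepsilon_0\{\omega\}$ is Kähler. By Lemma 2.2 and compactness, both this class and $\{\omega\}$ are nonnegative on all $B$-curves once $B$ has small diameter. This proves the necessity.

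Conversely, assume the inequality and put $\beta=\alpha-\varepsilon\{\omega\}$. We check the condition of 1.3 for $\beta$. Choose a ball $B$ of diameter less than $\varepsilon$ which meets $Y$. If $d=1$, then $Y\smallsetminus\overline B$ is a $B$-curve of class $\{Y\}$. If $d\ge2$, let $\pi:\widetilde Y\to Y$ be a resolution with a Kähler form $\gamma_0$. Apply 0.2 and 1.2 to $\pi^*\gamma+t\gamma_0$, where $t>0$. We get
$$\int_{\widetilde Y}\pi^*\beta\wedge(\pi^*\gamma+t\gamma_0)^{d-1}\ge0,$$
and we let $t\to0$. So $\beta$ is nef and $\alpha$ is Kähler. ∎

**2.3 Remark.** The ball cannot be shrunk to a point. By the Remmert–Stein theorem, a closed curve in $X\smallsetminus\{p\}$ extends to a compact curve, and a general torus has none.

## §3 Generic foams and the local maximum property

We denote geodesic balls by $D(x,r)$. We normalize the distance so that each $x\in X$ has a holomorphic chart $z^x$ centred at $x$ and a local potential $\varphi_x$ of $\omega$ with
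$$|z^x(y)|^2=d(x,y)^2+O(d(x,y)^3),\qquad \varphi_x(y)=d(x,y)^2+O(d(x,y)^3).$$
The sizes of the charts and all bounds can be taken uniform in $x$.

**3.1 Construction.** Fix $x_0\in X$ and a small $r>0$. Let $(y_j)$ be a maximal $r$-separated subset of $X$. For $1\le i\le n-1$, choose centres $x_{ij}\in D(y_j,r/4)$ and heights $c_{ij}\in[0,50r^2]$. For a given $i$ and $x\in X$, consider the numbers
$$c_{ij}-\varphi_{x_{ij}}(x),\qquad d(x,x_{ij})<12r.$$
Let $p_i(x)$ be the largest of them, and let $q_i(x)$ be the mean of the two largest.

At least two centres $x_{ij}$ lie within distance $7r$ of $x$. So for small $r$ the two largest numbers come from centres within distance $11r$. It follows that $p_i$ and $q_i$ are locally maxima of finitely many flat functions. In particular they are continuous and $\omega$-psh. We call
$$F_i=\{p_i=q_i\}$$
the $i$-th *foam*. The function $p_i$ is flat outside $F_i$. We put $Z=F_1\cap\dots\cap F_{n-1}$.

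For any choice of centres, we fix the heights so that $x_0\in Z$. To do so, start with all heights zero. For each $i$, raise the height of a second centre within distance $7r$ of $x_0$ until it ties with the maximum at $x_0$.

We now choose the centres. Put $R=30n+14$. Fix a point $y$ of the net. For each $i$, fix $2n$ distinct indices $j_{ia},j'_{ia}$, $1\le a\le n$, whose net points lie in $D(y,Rr)$. Set
$$\nu_{ia}=r^{-1}\big(z^y(x_{i,j_{ia}})-z^y(x_{i,j'_{ia}})\big),\qquad \ell_{ia}(z)=\langle z,\nu_{ia}\rangle,$$
$$e_a=\ell_{1a}\wedge\dots\wedge\ell_{n-1,a}\in\Lambda^{n-1}(\mathbb C^n)^*\simeq\mathbb C^n,\qquad \Delta=\det(e_1,\dots,e_n).$$

**3.2 Lemma.** *There is $\kappa>0$ such that, for every small $r$, the centres can be chosen with $|\Delta|\ge\kappa$ for all choices of $y$ and of the indices.*

*Proof.* Choose the centres independently and uniformly in their balls. For a fixed choice of indices, the vectors $\nu_{ia}$ are independent. They are bounded and have bounded densities, uniformly in $r$. Since $\Delta$ is a fixed nonzero polynomial in the $\overline\nu_{ia}$, the probability that $|\Delta|<\kappa$ tends to $0$ with $\kappa$, uniformly in $r$.

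Each of these events shares a centre with a bounded number of the others, again uniformly in $r$. By the Lovász local lemma [EL75], for small $\kappa$ they can all be avoided. ∎

**3.3 Definition.** *A closed set $E$ has the local maximum property on an open set $U$ if there is no point $x\in E\cap U$ and no smooth strictly psh function near $x$ whose restriction to $E$ has a local maximum at $x$.*

Subtracting $\varepsilon|z-x|^2$ shows that it is enough to exclude strict local maxima. Hence the property passes to local Hausdorff limits.

**3.4 Proposition.** *Fix a small $\rho>0$. If $r$ is small enough and the centres are as in 3.2, there is no closed set $E\subset Z$ with a point $x\in E$ such that:*

*(a) $E$ has the local maximum property on $D(x,\rho)$;*

*(b) $x$ lies on the boundary of an open geodesic ball of radius $\rho$ which is disjoint from $E$.*

*Proof.* Suppose that such pairs $(E_r,x_r)$ exist for a sequence $r\to0$. Let $y$ be a net point within distance $r$ of $x_r$, and use the coordinates $z^y/r$. After passing to a subsequence, we have the following limits.

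- The point $x_r$ tends to a point $o$ with $|o|\le1$.
- The centres tend to separated discrete sets $(\xi_{ij})_j$, and $c_{ij}/r^2\to\gamma_{ij}$.
- The sets $E_r$ tend to a closed set $E\ni o$ with the local maximum property on $\mathbb C^n$.

By (b), $E\subset\{\operatorname{Re}\ell\le0\}$ for a nonconstant complex affine function $\ell$ with $\ell(o)=0$. For each $p\in E$ and each $i$, the point $p$ lies on a wall
$$\gamma_{ij}-|z-\xi_{ij}|^2=\gamma_{ij'}-|z-\xi_{ij'}|^2,\tag{3.5}$$
where $j\ne j'$ and both centres are within distance $11$ of $p$. This wall is a real hyperplane $\operatorname{Re}\langle z,\xi_{ij}-\xi_{ij'}\rangle=\text{const}$.

The set $E_0=E\cap\{\ell=0\}$ also has the local maximum property. Indeed, $-\log|1-\ell|$ is pluriharmonic near $E$, zero on $E_0$ and negative on $E\smallsetminus E_0$. If a strictly psh function $\psi$ had a strict local maximum on $E_0$, then $\psi-t\log|1-\ell|$ would have a local maximum on $E$ for large $t$.

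Testing with $|z-o|^2$ shows that $E_0$ meets every sphere centred at $o$. For $1\le a\le n$, consider the nonempty relatively open set
$$O_a=\{z\in E_0:\ 30a-1<|z-o|<30a+1\}.$$
Choose one wall (3.5) for each $i$, and take the points which lie on all these walls and are within distance $11$ of all their centres. Finitely many closed sets of this form cover $O_a$. So one of them contains a neighbourhood in $E_0$ of some point $p_a\in O_a$. Write its walls as $\operatorname{Re}\ell_{ia}=b_{ia}$. The function
$$|\ell|^2+\sum_{i=1}^{n-1}(\operatorname{Re}\ell_{ia}-b_{ia})^2$$
vanishes on $E_0$ near $p_a$, so it cannot be strictly psh. This means that $d\ell\wedge e_a=0$.

Thus $e_1,\dots,e_n$ lie in a hyperplane, and their determinant is zero. On the other hand, $|p_a-p_b|>28$ for $a\ne b$, so different values of $a$ use different centres. All these centres have norm at most $30n+13$. Lemma 3.2 therefore gives $|\det(e_1,\dots,e_n)|\ge\kappa$, a contradiction. ∎

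**3.6 Theorem.** *Given a ball $B$ and a point $x_0$, there are foams $F_1,\dots,F_{n-1}$ through $x_0$ and a function $h\in C^\infty(X,\mathbb R)$ such that*
$$h<0\ \text{ on } Z\smallsetminus B,\qquad dd^ch>0\ \text{ at every point of } Z\cap\{h\le0\}.$$

*Proof.* Choose $D=D(p,\rho)$ with $D(p,3\rho)\subset B$, and take the foams given by 3.4. It suffices to find $h$ with
$$dd^ch>0\text{ on }Z\smallsetminus D,\qquad h>0\text{ on }\overline D,\qquad h<0\text{ on }Z\smallsetminus B.$$
These conditions define an open convex cone in a direct sum of three spaces of continuous sections on compact sets. Suppose that no $h$ satisfies them. The Hahn–Banach theorem then gives a positive current $T$ of bidimension $(1,1)$ supported in $Z\smallsetminus D$, and positive measures $\mu_0$ on $\overline D$ and $\mu_1$ on $Z\smallsetminus B$, not all zero, such that
$$\langle T,dd^ch\rangle+\mu_0(h)-\mu_1(h)=0\qquad\text{for all }h.\tag{3.7}$$
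The two measures have disjoint supports, so both supports lie in $E=\operatorname{Supp}T$. In particular $E\neq\emptyset$.

We claim that $E$ has the local maximum property outside $\operatorname{Supp}\mu_1$. Suppose that a strictly psh function $\psi$ has a strict local maximum $0$ on $E$ at $x\notin\operatorname{Supp}\mu_1$. Let $\chi$ be smooth and convex, zero on $(-\infty,0]$, with $\chi'>0$ on $(0,\infty)$. Let $\zeta\ge0$ be a cutoff with small support, equal to $1$ near $x$. For small $\delta>0$, the function $h=\zeta\,\chi(\psi+\delta)$ is nonnegative and satisfies $\mu_1(h)=0$. Moreover $dd^ch\ge0$ along $E$ and $dd^ch>0$ at $x$. This contradicts (3.7).

If $\mu_0\ne0$, then $E$ meets $\partial D$, avoids $D$, and has the local maximum property on $B$. This contradicts 3.4.

If $\mu_0=0$, taking $h=1$ gives $\mu_1=0$. Then $E$ has the local maximum property on all of $X$. The distance to $E$ is at least $\rho$ at $p$, so by connectedness it equals $\rho$ at some point. This again contradicts 3.4. ∎

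## §4 Lowering a potential along the support of its current

**4.1 Definition.** *A pair $(u,g)$ of real functions on $X$ is admissible if $g$ is smooth with $\omega+dd^cg>0$, if $u\ge g$ is continuous, and if $u$ is flat on $\{u>g\}$. We write*
$$K=\{u=g\},\qquad G_t=\{u>g+t\}\ \ (t\ge0),\qquad G=G_0.$$

By the submean value inequality, $u$ is then $\omega$-psh. The function $g-u$ is strictly psh on $G$, so $-\log(u-g-t)$ is a strictly psh exhaustion of $G_t$. Hence every $G_t$ is Stein. Also $G_t\Subset G_s$ for $t>s$.

We first split $\omega$ into Chern forms on the union of two Stein sets. It is essential that the weights have a lower bound depending only on $X$. Put
$$\lambda=\frac1{2b_2(X)+2}.$$

**4.2 Lemma.** *Let $(u,g)$ be admissible, let $S\subset X$ be a Stein open set, let $S'\Subset S$, and let $\eta>0$. There are an integer $m\ge1$, finitely many weights $\lambda_a\ge\lambda$ with sum $1$, Hermitian holomorphic line bundles $L_a$ on $G\cup S$ with Chern forms $m\omega_a$, and nowhere vanishing holomorphic sections $e_a$ of $L_a$ on $G_{\eta/2}$, such that:*

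*(a) $\sum\lambda_a\omega_a=\omega$ on $G\cup S$;*

*(b) each $\omega_a$ is as close to $\omega$ as we please, uniformly on $G_\eta\cup S'$;*

*(c) the functions $v_a=\frac1m\log|e_a|$ satisfy $|v_a-u|\le\eta$ on $G_\eta$.*

*Proof.* The sets $G$, $S$ and $G\cap S$ are Stein. The Mayer–Vietoris sequence gives $H^2(G\cup S,\mathcal O)=0$.

The kernel of $H^2(X,\mathbb R)\to H^2(G,\mathbb R)$ is defined over $\mathbb Q$. It contains $\{\omega\}$, since $\omega=-dd^cu$ on $G$. Take a basis $y_1,\dots,y_b$ of this kernel consisting of integral classes. Write $\{\omega\}=\sum t_ly_l$, with $t_1\ne0$. There is a compact manifold with boundary between $G_{\eta/4}$ and $G$, and on it the $y_l$ are torsion. After replacing them by multiples, we may assume that they vanish in $H^2(G_{\eta/4},\mathbb Z)$.

Let $A_l$ be a smooth Hermitian line bundle with Chern class $y_l$. For $l\ge2$, the vanishing of $H^2(G\cup S,\mathcal O)$ lets us choose a unitary connection on $A_l$ over $G\cup S$ whose Chern form $\theta_l$ has type $(1,1)$. The closed $(1,1)$-form
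$$\theta_1=t_1^{-1}\Big(\omega-\sum_{l\ge2}t_l\theta_l\Big)$$
represents $y_1$, so it is the Chern form of a unitary connection on $A_1$. All the $A_l$ are now holomorphic on $G\cup S$, and $\sum t_l\theta_l=\omega$.

On the Stein manifold $G_{\eta/4}$ these bundles are topologically trivial, so they have holomorphic frames $\sigma_l$. The function $P=u-\sum t_l\log|\sigma_l|$ is pluriharmonic there.

On a Stein manifold, every class in $H^1(\,\cdot\,,\mathbb C)$ contains a closed holomorphic $1$-form. Hence every real class is that of $d^c$ of a pluriharmonic function. The image of $H_1(G_{\eta/2},\mathbb Z)$ in $H_1(G_{\eta/4},\mathbb Z)$ is finitely generated. So adding to $P$ a small combination of finitely many pluriharmonic functions makes the periods of $d^cP$ on this image rational. We obtain an integer $q\ge1$ and a nowhere vanishing holomorphic function $\phi$ on $G_{\eta/2}$ with
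$$|P-q^{-1}\log|\phi||\le\eta/2.$$

Choose a small simplex in $\mathbb R^b$ with rational vertices $t^0,\dots,t^b$, in which $t=(t_l)$ has barycentric coordinates $\lambda_a\ge1/(2b+2)$. Let $m$ be a multiple of $q$ and of all the denominators. Put
$$L_a=\bigotimes_lA_l^{mt^a_l},\qquad e_a=\phi^{m/q}\bigotimes_l\sigma_l^{mt_l^a}.$$
Then (a) holds, and (b) and (c) hold if the simplex is small enough. ∎

We use Hörmander's estimate in the following form [De82]. Let $L$ be a line bundle on a Stein open subset of $X$, with a possibly singular metric whose curvature is at least $C\omega$, where $C$ depends only on $(X,\omega)$. Then for every $\overline\partial$-closed $L$-valued $(0,1)$-form $\beta$ in $L^2$, the equation $\overline\partial t=\beta$ has a solution with $\|t\|_{L^2}\le\|\beta\|_{L^2}$. We also use the standard interior estimate
$$|t(x)|\le C\Big(\delta^{-n}\|t\|_{L^2(D(x,\delta))}+\delta\sup_{D(x,\delta)}|\overline\partial t|\Big).\tag{4.3}$$
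For a metric whose local weights are $k$ times fixed smooth functions, (4.3) holds uniformly in $k$ provided $\delta\le1/k$.

In the situation of 4.2, fix a smooth cutoff $0\le\vartheta\le1$ with support in $G_\eta$, equal to $1$ on $G_{2\eta}$. For a fixed $a$ and a multiple $k$ of $m$, write $L=L_a^{k/m}$ and $e=e_a^{k/m}$. Thus $|e|=\exp(kv_a)$.

**4.4 Lemma.** *Assume that $S'$ is Stein and that $\omega_a+dd^cg\ge c\,\omega$ on $S'$ for some $c>0$. Let $x_0\in K$ and $S''\Subset S'$. For large $k$ there is a holomorphic section $f$ of $L$ on $S'$, vanishing at $x_0$ if $x_0\in S'$, such that*
$$|f-\vartheta e|\le \exp k(g+4\eta)\qquad\text{on }S''.$$
*In particular $|f/e-1|\le\exp(-k\eta)$ on $S''\cap G_{6\eta}$.*

*Proof.* The form $\overline\partial(\vartheta e)$ vanishes on a fixed neighbourhood of $x_0$ and is bounded by $C\exp k(g+3\eta)$. Let $\xi\le0$ be quasi-psh on $X$, smooth outside $x_0$, and equal to $n\log|z^{x_0}|$ near $x_0$. For large $k$, Hörmander's estimate gives a solution of $\overline\partial t=\overline\partial(\vartheta e)$ on $S'$ with
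$$\int_{S'}|t|^2\exp(-2kg-2\xi)\,\omega^n\le C\exp(6k\eta).$$
If $x_0\in S'$, integrability forces $t(x_0)=0$. By (4.3), $|t|\le Ck^n\exp k(g+3\eta)$ on $S''$. Take $f=\vartheta e-t$. The last assertion follows from $|e|\ge\exp k(g+5\eta)$ on $G_{6\eta}$. ∎

The next statement is the main step. The amount by which $g$ is lowered does not depend on $u$.

**4.5 Proposition.** *Let $(u,g)$ be admissible and let $x_0\in K$. Let $\chi\ge0$ be a smooth function with compact support in a ball, such that*
$$\omega+dd^c(g-(n+1)\chi)>0.$$
*For every $\varepsilon>0$ there is an admissible pair $(u',g')$, with associated sets $K'$ and $G'$, such that $x_0\in K'$ and*
$$g'=g-\lambda\chi+c_0\ \text{ for a constant }c_0\in[0,\varepsilon],\qquad G_\varepsilon\subset G',\qquad |u'-u|\le\varepsilon\text{ on }G_\varepsilon.$$

*Proof.* Put $N=n+14$ and $\eta=\varepsilon/(N+11)$. Choose balls $S''\Subset S'\Subset S$ and a cutoff $0\le\zeta\le1$, with support in $S''$ and equal to $1$ near $\operatorname{Supp}\chi$. Apply Lemma 4.2, with $\omega_a$ so close to $\omega$ that
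$$\omega_a+dd^c(g-\tau\chi)\ge c\,\omega\quad\text{on }G_\eta\cup S',\qquad 0\le\tau\le n+1,$$
for some $c>0$. Below, $k$ is a large multiple of $m$, and constants do not depend on $k$. In the first three steps $a$ is fixed.

*Step 1. A glued section.* Take $f$ from Lemma 4.4 and set
$$s=\vartheta e+\zeta(f-\vartheta e),\qquad w_a=\tfrac1k\log|s|.$$
The section $s$ has compact support in $G_\eta\cup S''$, and we put $w_a=-\infty$ outside this set. By 4.4 and the Cauchy estimates for $f/e-1$,
$$|s|\le2\exp k(u+4\eta),\qquad w_a\le u+5\eta,\qquad \|w_a-v_a\|_{C^2(G_{7\eta})}\to0.\tag{4.6}$$
Near $\operatorname{Supp}\chi$ we have $s=f$, which is holomorphic. Elsewhere
$$\overline\partial s=(1-\zeta)e\,\overline\partial\vartheta+(f-\vartheta e)\,\overline\partial\zeta$$
is bounded by $C\exp k(g+4\eta)$. Hence everywhere
$$|\overline\partial s|\le C\exp k\big(g-(n+1)\chi+4\eta\big).\tag{4.7}$$

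*Step 2. Correction on a Stein set.* Let $U=\{w_a>g-\chi+13\eta\}$. By (4.6), $U\subset\operatorname{Supp}\chi\cup G_{8\eta}$. Near $U\cap\operatorname{Supp}\chi$ we have $dd^cw_a=-\omega_a$. On $G_{8\eta}$ the same holds up to an error tending to zero. So $g-\chi-w_a$ is strictly psh on $U$. The function $-\log(w_a-g+\chi-13\eta)$ is then a strictly psh exhaustion, and $U$ is Stein.

By (4.7) and Hörmander's estimate, there is a smooth solution of $\overline\partial t=\overline\partial s$ on $U$ with
$$\int_U|t|^2\exp\big(-2k(g-(n+1)\chi)\big)\,\omega^n\le C\exp(8k\eta).\tag{4.8}$$

*Step 3. A pointwise bound.* Let $U_a=\{w_a>g-\chi+N\eta\}$. For $x\in U_a$ put
$$\delta_x=\exp\big(-k(\chi(x)+\eta)\big).$$
We claim that $D(x,\delta_x)\subset U$.

If $x\in G_{8\eta}$, this follows from the uniform Lipschitz bound for $w_a$ given by (4.6). Otherwise $x\in\operatorname{Supp}\chi$ and $u(x)\le g(x)+8\eta$. Then $s$ is holomorphic on $D(x,1/k)$. By (4.6) and the uniform continuity of $u$, it is bounded there by $\exp k(g(x)+13\eta)$. Use a power of a fixed local frame of $L_a$, normalized at $x$. By the Cauchy estimates, the variation of $s$ on $D(x,\delta_x)$ is at most
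$$Ck\exp k\big(g(x)-\chi(x)+12\eta\big),$$
which is negligible compared with $|s(x)|$. This proves the claim.

Now (4.3), (4.7) and (4.8) give
$$|t(x)|\le C\delta_x^{-n}\exp k\big(g-(n+1)\chi+4\eta\big)(x)=C\exp k\big(g-\chi+(n+4)\eta\big)(x).$$
For large $k$ this is at most $\frac12|s(x)|$. So $s-t$ is holomorphic and has no zero on $U_a$. The function $v_a'=\frac1k\log|s-t|$ satisfies
$$dd^cv'_a=-\omega_a,\qquad |v_a'-w_a|\le1/k\qquad\text{on }U_a.$$

*Step 4. Averaging.* The function $v'=\sum\lambda_av_a'$ is flat on $U^*=\bigcap_aU_a$. By 4.2(c) and (4.6),
$$G_{(N+2)\eta}\subset U^*,\qquad |v'-u|\le2\eta\ \text{ on }G_{(N+2)\eta}.$$
At a point of $\partial U^*$ we have $w_a=g-\chi+N\eta$ for some $a$. At such a point $u\le g+(N+2)\eta$, so $w_b\le g+(N+7)\eta$ for every $b$. Since $\lambda_a\ge\lambda$,
$$\limsup v'\le g-\lambda\chi+(N+8)\eta\qquad\text{along }\partial U^*.$$
Define
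$$g'=g-\lambda\chi+(N+9)\eta,\qquad u'=\begin{cases}\max(v',g')&\text{on }U^*,\\ g'&\text{elsewhere.}\end{cases}$$
This pair is admissible. On $G_\varepsilon=G_{(N+11)\eta}$ we have $v'>g'$ and $|u'-u|\le2\eta$.

Finally, if $x_0\in\operatorname{Supp}\chi$, then $s(x_0)=f(x_0)=0$. Otherwise $\chi(x_0)=0$ and $w_a(x_0)\le g(x_0)+5\eta$. In both cases $x_0\notin U^*$, so $x_0\in K'$. ∎

**4.9 Corollary.** *Let $(u,g)$ be admissible, let $x_0\in K$, let $W$ be an open neighbourhood of $K$, and let $M>0$. There is an admissible pair $(u',g')$ with*
$$g'\le-M,\qquad x_0\in K'\subset W,\qquad u'\ge u-1\ \text{ on }X\smallsetminus W.$$

*Proof.* Let $\chi_1,\dots,\chi_p$ be a partition of unity subordinate to balls. Choose $\tau>0$ such that
$$\omega+dd^c\Big(g-\tau\sum_j c_j\chi_j\Big)>0\qquad\text{for all }c_j\in[0,n+1].$$
We can then apply 4.5 successively with $\tau\chi_1,\dots,\tau\chi_p$. If the numbers $\varepsilon$ are small, this round replaces $g$ by $g-c$, where $c\ge\lambda\tau/2$ is a constant. So the same $\tau$ serves for the next round, and a number of rounds fixed in advance brings $g$ below $-M$.

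At each step $X\smallsetminus W$ is a compact subset of the current set $G$. We choose $\varepsilon$ so small that it lies in $G_\varepsilon$, and so that all the numbers $\varepsilon$ add up to less than $1$. ∎

## §5 Proof of the existence theorem

We now prove Theorem 0.2.

*Step 1. A Stein neighbourhood.* Take the foams $F_i\ni x_0$ and the function $h$ given by 3.6. After multiplying $h$ by a large constant, we find an open set $W\supset Z$ such that
$$h<-1\text{ on }W\smallsetminus B,\qquad dd^ch>\omega\text{ on }W\cap\{h\le0\}.$$
Choose open sets $W_i\supset F_i$ with $\bigcap W_i\Subset W$.

Let $p_i,q_i$ be as in 3.1, and choose $\delta>0$ with $p_i-q_i>2\delta$ outside $W_i$. By Richberg's theorem there is a smooth strictly $\omega$-psh function $g_i^0$ with
$$q_i+\delta<g_i^0<q_i+2\delta.$$
Put $u_i^0=\max(p_i,g_i^0)$. The pair $(u_i^0,g_i^0)$ is admissible, and its set $K$ contains $F_i$ and lies in $W_i$.

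Choose $C_0>0$ with $|h|\le C_0$ and $u_i^0-1\ge-C_0$. By 4.9 there are admissible pairs $(u_i,g_i)$ with
$$g_i\le-3C_0-2,\qquad u_i(x_0)=g_i(x_0),\qquad u_i\ge-C_0\ \text{ outside }W_i.$$
Set
$$\psi=\max\big(h,\ u_1+h+2C_0,\ \dots,\ u_{n-1}+h+2C_0\big),$$
$$S=\{\psi<0\},\qquad S'=\{\psi<-\tfrac14\},\qquad S''=\{\psi<-\tfrac12\}.$$
Outside $\bigcap W_i$ we have $\psi\ge0$. So $S\subset W\cap\{h<0\}$, and $\psi$ is continuous and strictly psh on $S$. Hence $S''\Subset S'\Subset S$ are Stein.

Put $\eta=1/10$, $G_{i,t}=\{u_i>g_i+t\}$, $E_i=X\smallsetminus G_{i,7\eta}$ and $E=\bigcap_iE_i$. On $E$ we have $u_i\le-3C_0-1$ for all $i$. So $E\subset W$, and $\psi\le-1$ on $E\smallsetminus B$. Therefore
$$E\smallsetminus B\ \text{ is a compact subset of }S''\text{ containing }x_0.\tag{5.1}$$

*Step 2. The curves.* Apply Lemmas 4.2 and 4.4 to each pair $(u_i,g_i)$, with these Stein sets and a common large $k$. We get weights $\lambda_{ia}$, forms $\omega_{ia}$, and line bundles with Chern forms $k\omega_{ia}$. These bundles have frames $e_{ia}$ on $G_{i,\eta}$, with $|e_{ia}|=\exp(kv_{ia})$, and holomorphic sections $f_{ia}$ on $S'$ vanishing at $x_0$. Moreover
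$$\sup_{S''\cap G_{i,6\eta}}|f_{ia}/e_{ia}-1|<\tfrac12.\tag{5.2}$$
For a multi-index $\mathbf a=(a_1,\dots,a_{n-1})$, put $Y_{\mathbf a,0}=S''$ and
$$Y_{\mathbf a,j}=\{x\in S'':\ f_{1a_1}(x)=\dots=f_{ja_j}(x)=0\}.$$

Since $S'$ is Stein, the sections vanishing at $x_0$ have no other common zero, and they realize every differential at $x_0$. We perturb the $f_{ia}$ slightly by such sections, successively in $i$, keeping (5.2). By the Bertini–Sard theorem, we can make every $Y_{\mathbf a,j}$ a smooth transverse intersection with no component in $A$.

By (5.2), $Y_{\mathbf a,j}\subset E_1\cap\dots\cap E_j$. It follows from (5.1) that
$$C_{\mathbf a}=Y_{\mathbf a,n-1}\smallsetminus\overline B$$
is closed in $X\smallsetminus\overline B$. So $C_{\mathbf a}$ is a smooth $B$-curve through $x_0$.

Choose sections $\sigma_i$ on $S'$ with $\sigma_i(x_0)\ne0$, and replace $f_{ia_i}$ by $f_{ia_i}+t_i\sigma_i$. For small $t\in\mathbb C^{n-1}$, inequality (5.2) persists. This gives a holomorphic family of $B$-curves covering a neighbourhood of $x_0$.

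*Step 3. Their classes.* Let $\rho_i$ be a smooth cutoff with support in $G_{i,6\eta}$, equal to $1$ on $G_{i,7\eta}$. Define smooth closed forms
$$\tau_{ia}=\omega_{ia}+dd^c(\rho_iv_{ia})\ \text{ on }S'',\qquad \tau_i=\omega+dd^c\Big(\rho_i\sum_a\lambda_{ia}v_{ia}\Big)\ \text{ on }X.$$
They all vanish outside $E_i$. By 4.2(a), $\tau_i=\sum_a\lambda_{ia}\tau_{ia}$ on $S''$.

By (5.2), we can write $f_{ia}=e_{ia}\exp F_{ia}$ on $S''\cap G_{i,6\eta}$, with $F_{ia}$ holomorphic and single-valued. On $S''$ put
$$\beta_{ia}=\frac1k\,d^c\log|f_{ia}|-d^c(\rho_iv_{ia})-\frac1{2\pi k}\,d(\rho_i\operatorname{Im}F_{ia}).$$
This $1$-form has locally integrable coefficients and vanishes outside $E_i$. The Poincaré–Lelong formula gives
$$d\beta_{ia}=k^{-1}[f_{ia}=0]-\tau_{ia}.$$
The same identity holds for the restriction of $\beta_{ja_j}$ to the manifold $Y_{\mathbf a,j-1}$.

Let $\theta$ be a closed $2$-form with compact support in $X\smallsetminus\overline B$. On $Y_{\mathbf a,j-1}$, the form
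$$\beta_{ja_j}\wedge\tau_{j+1,a_{j+1}}\wedge\dots\wedge\tau_{n-1,a_{n-1}}\wedge\theta$$
is supported in $E\smallsetminus B$, so it has compact support by (5.1). Applying Stokes' formula for $j=1,\dots,n-1$, we get
$$k^{1-n}\int_{C_{\mathbf a}}\theta=\int_{S''}\tau_{1a_1}\wedge\dots\wedge\tau_{n-1,a_{n-1}}\wedge\theta.$$
Multiply by $\lambda_{\mathbf a}=\prod_i\lambda_{ia_i}$ and sum over $\mathbf a$. Using (5.1) once more, we find
$$\sum_{\mathbf a}\lambda_{\mathbf a}k^{1-n}\int_{C_{\mathbf a}}\theta=\int_X\tau_1\wedge\dots\wedge\tau_{n-1}\wedge\theta=\int_X\omega^{n-1}\wedge\theta.$$
Every class in $H^2(X,\mathbb R)$ has such a representative $\theta$. Hence
$$\{\omega\}^{n-1}=\sum_{\mathbf a}\lambda_{\mathbf a}k^{1-n}\{C_{\mathbf a}\},$$
and Theorem 0.2 is proved. ∎
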